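\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{conjecture}{Conjecture}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}

\newcommand{\A}{\mathbb A}
\newcommand{\U}{\mathbb U}
\newcommand{\Q}{\mathbb Q}
\newcommand{\N}{\mathbb N}
\newcommand{\age}{\mathrm{Age}(\A)}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\Left}{\mathrm{Left}}
\newcommand{\Right}{\mathrm{Right}}
\newcommand{\wqo}{\textsc{wqo}}

\title{WQO dichotomy for all homogeneous structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Lasota's WQO Dichotomy Conjecture says that for Petri nets over a homogeneous data domain there are only two possibilities: the labeled finite substructures of the domain are well quasi-ordered, or all the standard decision problems are undecidable. Lasota and Pi\'orkowski proved it for strongly homogeneous 3-graphs.

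We prove the conjecture in full, for every finite relational signature. The decidable domains turn out to be exactly the monadically NIP ones. They are also exactly the domains whose age has no infinite antichain, and exactly those whose age grows at most exponentially. For finite signatures this settles a question of Macpherson and a conjecture of Braunfeld and Laskowski.
\end{abstract}

\section{Introduction}

The tokens of a Petri net with data carry elements of an infinite relational structure $\A$, and a transition fires only on values that satisfy its guard. When $\A$ is a pure set or a dense order, termination, boundedness and coverability are decidable~\cite{LNORW}, because the configurations form a well quasi-order (\wqo). Lasota~\cite{Las16} extended this argument to every effective homogeneous structure that \emph{admits \wqo}, meaning that its finite substructures, labeled by any \wqo, are again a \wqo. He conjectured that nothing else leads to decidability.

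\begin{conjecture}[WQO Dichotomy Conjecture \cite{Las16}]\label{conj}
If an effective homogeneous structure $\A$ does not admit \wqo, then every standard problem is undecidable for Petri nets with data $\A$.
\end{conjecture}

For graphs and directed graphs the conjecture follows from the classifications of the homogeneous ones. Lasota and Pi\'orkowski~\cite{LP} proved it for strongly homogeneous 3-graphs, that is, complete graphs with 3-colored edges and strong amalgamation. They left open both the removal of strong amalgamation and the case of more colors.

\paragraph{Contributions.}
We prove Conjecture~\ref{conj} for any finite number of relations of any arities (Theorem~\ref{thm:main}). Neither strong amalgamation nor effectiveness is needed.

The proof rests on a statement that does not mention nets (Theorem~\ref{thm:core}). A monadically NIP homogeneous structure admits \wqo\ and has at most exponentially many substructures of each size. Every other homogeneous structure encodes an infinite path in a form that a net can use, and its finite substructures contain an infinite antichain even without labels.

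Braunfeld and Laskowski~\cite[Conjecture~1]{BL}, extending a question of Macpherson \cite[Question~2.2.7]{Mac}, conjectured that monadic NIP, at most exponential growth, and absence of infinite antichains are equivalent for homogeneous $\omega$-categorical structures. We obtain this for finite signatures. Their conjecture also allows infinite signatures, and we do not prove it in that generality.

\paragraph{Related research.}
Monadically NIP theories were first analyzed by Shelah~\cite{She}. We rely on the characterizations of Braunfeld and Laskowski~\cite{BL}. They also proved that failure of monadic NIP forces superexponential growth; their claim that it yields an antichain with four labels was withdrawn~\cite{BLcorr}. The monadically \emph{stable} $\omega$-categorical structures and their growth are well understood~\cite{Bod,Bra}.

The closest recent results concern graphs. Duron, M\"ahlmann and Toru\'nczyk~\cite{DMT} showed that a hereditary graph class which is a \wqo\ with two labels is monadically NIP and has bounded clique-width. Together with work of Dumas and Lopez~\cite{DL}, this gives Pouzet's conjecture for graphs: such a class is a \wqo\ with labels from any \wqo. Our theorem requires homogeneity, but it covers all arities, needs no labels, and derives \wqo\ \emph{from} monadic NIP.

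We borrow several ideas. Growing a path and checking each new vertex by a traversal comes from~\cite{LP}. Our modules adapt those of Gallai~\cite{Gal}, and Lemma~\ref{lem:descent} is a version of the familiar minimal bad sequence argument~\cite{NW} for substitution-closed classes. An unoccupied gap serves as a separator in Lemma~\ref{lem:antichain}, as it does in~\cite{DMT}.

\paragraph{Outline.}
Section~\ref{sec:prelim} fixes the definitions and Section~\ref{sec:results} states the results. Section~\ref{sec:nets} derives the conjecture from Theorem~\ref{thm:core}, which is proved in Sections~\ref{sec:proof}--\ref{sec:A}.

\section{Nets over a homogeneous data domain}\label{sec:prelim}

\paragraph{Homogeneous structures.}
Throughout, $\A$ is a countably infinite structure over a finite relational signature, and $r\ge2$ bounds the arities. We assume that $\A$ is \emph{homogeneous}: isomorphisms between finite induced substructures extend to automorphisms. Then $\A$ is $\omega$-categorical and eliminates quantifiers~\cite{Mac}. The class of finite structures that embed in $\A$ is $\age$, and $\A$ is \emph{effective} if membership in $\age$ is decidable.

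\paragraph{Admitting \wqo.}
A sequence $x_0,x_1,\dots$ in a quasi-order is \emph{bad} if there are no $i<j$ with $x_i\le x_j$. A \wqo\ is a quasi-order without infinite bad sequences. Given a quasi-order $Q$, compare members of $\age$ with elements labeled in $Q$ by embeddings that send each element to one with a greater or equal label. We say that $\A$ \emph{admits \wqo} if this is a \wqo\ whenever $Q$ is.

\paragraph{Petri nets with data.}
A net has finitely many places and transitions. Each arc carries a finite set of variables, and each transition has a guard, which is a first-order formula in the variables of its arcs. A configuration puts a finite multiset of elements of $\A$ on each place. To fire a transition, choose a valuation satisfying its guard, remove the values of the input variables from their places, and add the values of the output variables to theirs. A \emph{run} is a maximal sequence of firings. A configuration \emph{covers} another if it includes an image of it under an automorphism of $\A$.

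\paragraph{Standard problems.}
The structure $\A$ is fixed. The input contains a net and an initial configuration, with configurations given up to automorphism. The \emph{standard problems} ask:
\begin{itemize}
\item whether all runs are finite (\emph{termination});
\item whether a given place can receive a token (\emph{place non-emptiness});
\item whether a given configuration can be covered (\emph{coverability});
\item whether finitely many configurations are reachable, up to automorphism (\emph{boundedness});
\item whether every run visits a configuration that covers no member of a given finite set (\emph{inevitability}).
\end{itemize}

\begin{theorem}[\cite{Las16}]\label{thm:las}
The standard problems are decidable over every effective homogeneous structure that admits \wqo.
\end{theorem}

\paragraph{Types.}
The model theory we need can be found in~\cite{Sim}. We work in a sufficiently saturated and strongly homogeneous elementary extension $\U$ of $\A$. Every countable substructure of $\U$ embeds in $\A$. Tuples are finite, and $\bar a\equiv_B\bar b$ means that $\bar a$ and $\bar b$ have the same type over $B$. By quantifier elimination, the type of a tuple over $B$ is determined by the types of the $r$-tuples formed from its entries.

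A relation is \emph{$B$-invariant} if it is preserved by the group $\Aut(\U/B)$ of automorphisms fixing $B$ pointwise. For finite $B$ there are finitely many $B$-invariant relations of each arity, and all are definable over $B$.

The structure $\A$ is \emph{monadically NIP} if no expansion of a model of its theory by unary predicates has the independence property. We use this notion only through Theorem~\ref{thm:BL} below.

\section{Results}\label{sec:results}

\begin{theorem}\label{thm:main}
Let $\A$ be a homogeneous structure. If $\A$ admits \wqo, then all standard problems are decidable for Petri nets with data $\A$. Otherwise all of them are undecidable.
\end{theorem}

To state the core result we need a notion of path suited to nets. A token holds a single element, so a net that stores several tuples may confuse their entries. Call a $k$-tuple a \emph{mixture} of a family of $k$-tuples if, for each $l$, its $l$-th entry is the $l$-th entry of some member of the family. A \emph{coded path} consists of a quantifier-free formula $\psi(x,x',y_1,\dots,y_k)$ with $k\ge1$, elements $u_i\in\A$ and tuples $\bar w_i\in\A^k$, for $i\in\N$, such that:
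\begin{enumerate}
\item[(P1)] $\psi(u_i,u_{i+1},\bar w_i)$ holds for all $i$;
\item[(P2)] if $\psi(u_i,u_j,\bar y)$ holds for a mixture $\bar y$ of $\bar w_0,\bar w_1,\dots$, then $j=i+1$.
\end{enumerate}

\begin{example}
Take $\N^2$ with the relations $=_1$ and $=_2$ of having the same first and the same second coordinate. Then $u_i=(i,i)$, $w_i=(i,i+1)$ and the formula $x=_1y\wedge y=_2x'$ form a coded path.
\end{example}

\begin{theorem}\label{thm:core}
Let $\A$ be a homogeneous structure.
\begin{enumerate}
\item[A)] If $\A$ is monadically NIP, then it admits \wqo, and $\age$ has $2^{O(n)}$ members of size $n$ up to isomorphism.
\item[B)] Otherwise $\A$ has a coded path, and $\age$ contains an infinite antichain under embedding.
\end{enumerate}
\end{theorem}

If $\A$ is not monadically NIP, then for some $k$ the number of members of $\age$ of size $n$ is $\Omega(\lfloor n/k\rfloor!)$ \cite[Theorem~1.2]{BL}. Hence:

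\begin{corollary}
For a homogeneous structure $\A$ the following are equivalent:
\begin{enumerate}
\item $\A$ admits \wqo;
\item $\age$ has no infinite antichain;
\item $\age$ grows at most exponentially;
\item $\A$ is monadically NIP;
\item some (equivalently, every) standard problem is decidable for Petri nets with data $\A$.
\end{enumerate}
\end{corollary}

\section{Theorem~\ref{thm:core} implies Theorem~\ref{thm:main}}\label{sec:nets}

The decidability half follows from Theorem~\ref{thm:las} and the next lemma. The lemma is due to Pouzet~\cite{Pou}, and we recall its proof.

\begin{lemma}
If $\A$ admits \wqo, then $\age$ is defined by finitely many forbidden substructures. In particular, $\A$ is effective.
\end{lemma}

\begin{proof}
Let $B$ be a minimal finite structure outside $\age$. Order its domain linearly and its $r$-tuples lexicographically. Choose $C\in\age$ on the same domain so that the first $r$-tuple $\bar a$ with different atomic types in $B$ and $C$ comes as late as possible. Label each element of $C$ by the atomic type of $\bar a$ in $B$ and by the results of comparing the element with $a_1,\dots,a_r$. There are finitely many possible labels.

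If there are infinitely many minimal structures, we get two of them, $B$ and $B'$ with $|B|<|B'|$, and a label-preserving embedding $e:C\to C'$. It maps $\bar a$ to $\bar a'$, and tuples before $\bar a$ to tuples before $\bar a'$. The pullback of $B'$ along $e$ lies in $\age$, by minimality of $B'$. It agrees with $B$ on all tuples up to and including $\bar a$. This contradicts the choice of $C$ or the fact that $B\notin\age$.
\end{proof}

Now suppose that $\A$ does not admit \wqo. By Theorem~\ref{thm:core} it has a coded path, with formula $\psi$. Given a deterministic two-counter machine $\mathcal M$, we build a net that simulates $\mathcal M$ from zero counters. The construction uses only $\psi$ and the atomic type of the first vertex of the path.

We describe the net as a nondeterministic program. One control token marks the current instruction. A \emph{register} is a place that always holds exactly one token. A transition can read tokens and put them back, overwrite registers, guess elements, and test quantifier-free conditions.

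\paragraph{Memory.}
A \emph{segment of length $n$} consists of any $u_0,\dots,u_n$ and $\bar w_0,\dots,\bar w_{n-1}$ that satisfy (P1) and (P2) for these indices. Its elements $u_i$ are distinct: if $u_i=u_j$ with $i<j$, then $\psi(u_j,u_{i+1},\bar w_i)$ violates (P2).

The net stores a segment. One place holds $u_0,\dots,u_n$, and two registers hold $u_0$ and $u_n$. For each $l\le k$, two places $W_l$ and $V_l$ both hold the $n$ tokens given by the $l$-th entries of the $\bar w_i$. Initially $n=0$ and every token carries the first vertex of the coded path.

\paragraph{Pointers.}
A \emph{pointer} is a register holding some $u_i$, and it represents the number $i$. To increment it, read some $u_j$ and one token $y_l$ from each $W_l$, test $\psi(u_i,u_j,\bar y)$, and store $u_j$. By (P1) and (P2) this is possible exactly when $i<n$, and the result is $i+1$. Decrement is symmetric. Equality tests compare a pointer with $0$, with $n$, or with another pointer.

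\paragraph{Loops.}
To visit all tokens of $V_l$, move them one at a time to an auxiliary place while a dedicated pointer counts from $0$ to $n$. Since $V_l$ has exactly $n$ tokens, none is missed. A second loop of the same kind moves them back. Loops for different $l$ use different places and pointers, so they can be nested.

\paragraph{Extension.}
The net guesses $u_{n+1}$ and $\bar w_n$ into registers and tests $\psi(u_n,u_{n+1},\bar w_n)$. It then checks (P2) for all $i,j\le n+1$ and all mixtures of $\bar w_0,\dots,\bar w_n$. For this it uses nested loops: $i$ and $j$ are enumerated by pointers, each $y_l$ by a loop over $V_l$, and every loop has one extra round for the guessed value.

The new elements stay in registers during the check, so the pointers work correctly. If a test fails, the program blocks. Otherwise the new elements are added to the memory, which now holds a segment of length $n+1$.

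\paragraph{Simulation.}
The counters of $\mathcal M$ are two pointers. The net performs one extension before each step of $\mathcal M$, so they never overflow. We also allow the control token to be discarded at any time, which ends the run.

Every run simulates an initial part of the computation of $\mathcal M$ and spends finitely many firings on each step. Some run simulates the whole computation, namely one that guesses the coded path. Hence the following are equivalent to the halting of $\mathcal M$:
\begin{itemize}
\item the control token can reach the halting instruction;
\item all runs are finite;
\item every run eventually loses the control token;
\item the number of tokens is bounded.
\end{itemize}
By $\omega$-categoricity, the last condition says that finitely many configurations are reachable up to automorphism. So all five standard problems are undecidable. \qed

\section{Proof of Theorem~\ref{thm:core}}\label{sec:proof}

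The two cases start from the following result. Indiscernible sequences are indexed by $\Q$ and consist of tuples. An element \emph{cuts} such a sequence if the sequence is not indiscernible over it.

\begin{theorem}[Braunfeld and Laskowski {\cite[Theorem~1.1]{BL}, \cite{BLcorr}; see also \cite{BLind}}]\label{thm:BL}
If $\A$ is monadically NIP, then the following hold in $\U$.
\begin{enumerate}
\item[(DP)] (Dp-minimality.) No element cuts both of two mutually indiscernible sequences.
\item[(IT)] (Endless indiscernible triviality.) An indiscernible sequence that is cut by no element of a set $B$ is indiscernible over $B$.
\end{enumerate}
If $\A$ is not monadically NIP, then it admits coding on tuples: there are a formula $\varphi$, tuples $\bar a_s,\bar b_t$ and elements $c_{s,t}$ of $\U$, for $s,t\in\Q$, such that
\[
\varphi(\bar a_s,\bar b_t,c_{s',t'})\iff(s,t)=(s',t').
\]
\end{theorem}

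\paragraph{Sketch of the proof.}
In Case B) we learn to compare the coordinates of the elements $c_{s,t}$ by existential formulas that tolerate mixing (Lemma~\ref{lem:compare}). These comparisons encode the relation $j=i+d$ for every $d$ (Lemma~\ref{lem:code}). Taking $d=1$ gives a coded path, and combining three values of $d$ gives an antichain (Lemma~\ref{lem:antichain}).

In Case A) we repeatedly name finitely many elements and merge as many of the others as possible into \emph{modules}. The conclusion passes from each quotient back to the previous one (Lemma~\ref{lem:descent}). The main point is that some quotient is finite (Lemma~\ref{lem:stop}). If none were, we would find in $\U$ a module with finitely many types (Lemma~\ref{lem:finite}), and its conjugates would give a further merge.

\section{Case B) in the proof of Theorem~\ref{thm:core}}\label{sec:B}

Take $\varphi$, $\bar a_s$, $\bar b_t$, $c_{s,t}$ from Theorem~\ref{thm:BL}. We absorb any parameters of $\varphi$ into the $\bar a_s$ and make $\varphi$ quantifier-free. A \emph{grid element} is some $c_{s,t}$ or an entry of some $\bar a_s$ or $\bar b_t$. It has a \emph{sort}, which is $c$ or its position in $\bar a$ or in $\bar b$. It also has a horizontal coordinate $s$, a vertical coordinate $t$, or both. An element that occurs in the grid several times is always considered together with one occurrence.

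By the product Ramsey theorem and compactness (compare \cite[Section~2.2]{BLex}) we may assume \emph{symmetry}: the type of a tuple of grid elements depends only on their sorts, on the order type of their horizontal coordinates, and on the order type of their vertical coordinates. The grid is countable, so we may assume that it lies in $\A$.

\subsection{Comparing coordinates}

A \emph{ranged formula} is an existential formula in which each quantified variable ranges over a prescribed set of grid elements. Parameters from the grid are treated as variables with one-element ranges.

\begin{lemma}\label{lem:compare}
There are a nonempty open interval $H\subseteq\Q$, a finite set $S\subseteq\Q\setminus H$, a ranged formula $L(x,x')$, and a relation ${\lhd}\in\{<,=\}$ such that for all $s,s'\in H$ and $t,t'\in\Q$:
\begin{enumerate}
\item if $L(c_{s,t},c_{s',t'})$ holds, then $s\le s'$;
\item if $s\lhd s'$, then $L(c_{s,t},c_{s',t'})$ holds, with witnesses whose horizontal coordinates lie in $[s,s']\cup S$ and whose vertical coordinates are as close as we wish to $t$ or $t'$.
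\end{enumerate}
\end{lemma}

\begin{proof}
A \emph{test} consists of an open interval $J$, a quantifier-free formula $\theta(x,y_1,\dots,y_m,\bar z)$ with parameters from the tuples $\bar a_s$ with $s\notin J$, and a position in $\bar a$ for each $y_l$. For $\bar\imath\in J^m$, let $\bar a[\bar\imath]$ be the tuple whose $l$-th entry is the entry of $\bar a_{i_l}$ at the position of $y_l$. The variables $\bar z$ range over all entries of the tuples $\bar b_t$.

Call $(\bar\imath,\bar z,t)$ \emph{sensitive} if the truth value of $\theta(c_{s,t},\bar a[\bar\imath],\bar z)$ is not constant as $s$ ranges over $J$. The formula $\varphi$ gives a test with a sensitive triple. Among all such tests choose one with $m$ minimal. By symmetry, $m\ge1$.

\emph{In every sensitive triple, all entries of $\bar\imath$ are equal.} Indeed, by symmetry the truth value is constant on each interval into which the entries of $\bar\imath$ divide $J$. It is therefore non-constant on every neighborhood of some entry $i$. Shrink $J$ to a neighborhood of $i$ that contains no other entry, and turn each $y_l$ with $i_l\ne i$ into a parameter. If there is such an $l$, this decreases $m$.

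Fix a sensitive triple with $\bar\imath=(i,\dots,i)$. Let $v_<,v_=,v_>$ be its truth values for $s<i$, $s=i$ and $s>i$; they are not all equal. By symmetry, for every $t$ we can choose $\bar z$, with vertical coordinates as close to $t$ as we wish, that produces these same three values for every $i\in J$.

Inside $J$ choose an open interval $H$, two $m$-element sets $F^-<H<F^+$, and points $s^-\in F^-$ and $s^+\in F^+$. Let $S$ consist of $F^-\cup F^+$ and the coordinates of the parameters of $\theta$. Let $G^+(x,\bar y)$ say that there are $\bar z$ and $x^*\in\{c_{s^-,t}:t\in\Q\}$ such that, as truth values,
\[
\theta(x,\bar y,\bar z)\ne\theta(x^*,\bar y,\bar z)
\quad\text{and}\quad
\theta(x,\bar a[\bar\jmath],\bar z)=\theta(x^*,\bar a[\bar\jmath],\bar z)\ \text{ for all }\bar\jmath\in(F^+)^m.
\]
Suppose that $G^+(c_{s,t},\bar a[\bar\imath])$ holds with $s\in H$ and $\bar\imath\in H^m$. Take $\bar\jmath\in(F^+)^m$ of the same order type as $\bar\imath$. Then
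\[
\theta(c_{s^-,t},\bar a[\bar\imath],\bar z)=\theta(c_{s,t},\bar a[\bar\jmath],\bar z)=\theta(x^*,\bar a[\bar\jmath],\bar z)=\theta(x^*,\bar a[\bar\imath],\bar z)\ne\theta(c_{s,t},\bar a[\bar\imath],\bar z),
\]
where the first and third equalities hold by symmetry. So $(\bar\imath,\bar z,t)$ is sensitive, $\bar\imath=(i,\dots,i)$ for some $i$, and $s\ge i$.

Conversely, for $s,i\in H$, the formula $G^+(c_{s,t},\bar a[i,\dots,i])$ holds whenever the value among $v_<,v_=,v_>$ that corresponds to $s$ differs from $v_<$. As witnesses take $x^*=c_{s^-,t}$ and the $\bar z$ chosen above.

Define $G^-$ in the mirror way, using $s^+$ and $F^-$. It implies that $\bar\imath=(i,\dots,i)$ and $s\le i$, and it holds whenever the value corresponding to $s$ differs from $v_>$. Put
\[
L(x,x')\ :=\ \exists\bar y\ \bigl(G^-(x,\bar y)\wedge G^+(x',\bar y)\bigr),
\]
where each $y_l$ ranges over the grid elements of its sort with coordinate in $H$. Item 1 follows, since $s\le i\le s'$. For item 2, if $v_<\ne v_>$, let $\lhd$ be $<$ and take $i$ strictly between $s$ and $s'$. Otherwise $v_=$ differs from both; let $\lhd$ be $=$ and take $i=s=s'$.
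\end{proof}

Exchanging the two directions gives $H'$, $S'$, $L'$ and $\lhd'$ that compare vertical coordinates. Call the coordinates in $S$ and $S'$ \emph{special}. From now on we identify each of $H$ and $H'$ with $\Q$ by an order isomorphism, and use the resulting names for non-special coordinates.

\subsection{Encoding paths}

\begin{lemma}\label{lem:code}
There are a quantifier-free formula $\psi(x,x',y_1,\dots,y_k)$, grid elements $u_i$ and $k$-tuples $\bar w_i^d$ of grid elements, for $i\ge0$ and $d\ge1$, with the following properties.
\begin{enumerate}
\item[(C1)] $\psi(u_i,u_{i+d},\bar w^d_i)$ holds.
\item[(C2)] If $\psi(u_i,u_j,\bar y)$ holds for a mixture $\bar y$ of $\bar w^d_0,\bar w^d_1,\dots$, then $j=i+d$.
\item[(C3)] For an integer $p$, let $\Left(p)$ consist of the $u_i$ with $i<p$ and the entries of the $\bar w_i^d$ with $i+d<p$. Let $\Right(p)$ consist of the $u_i$ and the entries of the $\bar w^d_i$ with $i>p$. There is a function $K$, independent of $p$, such that for every set $F$ of at most $f$ grid elements, the $(k+1)$-tuples from $\Left(p)\cup F$ have at most $K(f)$ types over $\Right(p)$.
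\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varepsilon=1/4$ if $\lhd$ is $<$, and $\varepsilon=0$ otherwise. Define $\varepsilon'$ from $\lhd'$ in the same way. Put
\[
u_i=c_{i,i},\qquad v^d_i=c_{i-\varepsilon,\;i+d+\varepsilon'},\qquad \tilde v^d_i=c_{i+\varepsilon,\;i+d-\varepsilon'}.
\]
Let $\psi$ be the quantifier-free part of a prenex form of
\[
\exists v\,\exists\tilde v\ \bigl(L(v,x)\wedge L'(x',v)\wedge L(x,\tilde v)\wedge L'(\tilde v,x')\bigr).
\]
By item 2 of Lemma~\ref{lem:compare}, this holds for $x=u_i$ and $x'=u_{i+d}$, with $v=v_i^d$ and $\tilde v=\tilde v_i^d$. Let $\bar w^d_i$ list all the witnesses. We choose them so that their non-special coordinates lie in $(i-1,i+d+1)$. This gives (C1).

In a mixture, $v=v^d_n$ and $\tilde v=\tilde v^d_{n'}$ for some $n,n'$, and every other variable takes a value in its range. By item 1 of Lemma~\ref{lem:compare}, and because the indices are integers, $\psi(u_i,u_j,\bar y)$ implies
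\[
n\le i,\qquad j\le n+d,\qquad i\le n',\qquad n'+d\le j.
\]
Hence $j=i+d$, which is (C2).

Non-special coordinates are below $p$ in $\Left(p)$ and above $p$ in $\Right(p)$. By symmetry, the type over $\Right(p)$ of a tuple from $\Left(p)\cup F$ is determined by the following data: which entries are which elements of $F$; the sorts of the other entries; and the order types of their coordinates together with the special coordinates and those of $F$. The number of possibilities is bounded in terms of $f$. This gives (C3).
\end{proof}

For $d=1$, conditions (C1) and (C2) give a coded path. In particular, the $u_i$ are distinct.

\subsection{Producing an antichain}

\begin{lemma}\label{lem:cross}
Let $X,Y\subseteq\A$ be disjoint, and suppose that the $(k+1)$-tuples from $X$ have at most $M$ types over $Y$. For each $d$, there are at most $2^{k+1}M$ indices $i$ such that the tuple $(u_i,u_{i+d},\bar w_i^d)$ lies in $X\cup Y$ and exactly one of $u_i,u_{i+d}$ lies in $X$.
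\end{lemma}

\begin{proof}
Otherwise there are two such indices $i\neq i'$ whose tuples have their entries from $X$ at the same positions, and whose subtuples at these positions have the same type over $Y$. Replace the subtuple for $i$ by the one for $i'$. We get $\psi(u_{i'},u_{i+d},\bar y)$ or $\psi(u_i,u_{i'+d},\bar y)$ for a mixture $\bar y$, contrary to (C2).
\end{proof}

\begin{lemma}\label{lem:antichain}
$\age$ contains an infinite antichain.
\end{lemma}

\begin{proof}
Put $b=2k+1$, and define in turn
\[
N=2^{k+1}K(0)+1,\qquad g=2^{k+1}K((N+1)b),\qquad D=N+2g+b+1,
\]
and $q=(D^2+D+1)(3k+1)+1$.

For $m>D$, take an initial interval of $\N$ made of $q$ intervals of length $D^2$, called \emph{anchors}, separated by $q-1$ intervals of length $m$. For $i$ in this initial interval, \emph{block $i$} consists of $u_i$ and the entries of $\bar w^1_i$ and $\bar w^N_i$. If $i$ is in an anchor, the block also contains the entries of $\bar w_i^D$. Let $B_m\in\age$ be the union of the blocks. The \emph{level} of an element is the index of the first block that contains it. A \emph{$d$-edge} of $B_m$ is a pair $\{u_i,u_{i+d}\}$ with both indices in the interval and with $\bar w_i^d$ included in block $i$.

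We show that $B_n$ does not embed in $B_m$ when $m>D+(N+1)|B_n|$. Since $|B_m|\ge m$, a sufficiently fast growing sequence of indices then gives an antichain.

Suppose that there is an embedding. For an integer $p$, let $X_p$ be the set of elements of $B_n$ whose image has level at most $p$, and let $Y_p=B_n\setminus X_p$. The image of $Y_p$ lies in $\Right(p)$. Call $p$ \emph{thin} if $[p-D,p]$ meets no anchor of $B_m$. The thin integers form intervals $T_0<T_1<\dots<T_q$. On $T_0$ the set $X_p$ is empty, and on $T_q$ the set $Y_p$ is empty.

\emph{Each anchor of $B_n$ has a side at each thin $p$.} The image of $X_p$ lies in $\Left(p)$, apart from at most $(N+1)b$ elements with levels in $[p-N,p]$. By (C3) and Lemma~\ref{lem:cross}, for each $d$ at most $g$ of the $d$-edges of $B_n$ join $X_p$ to $Y_p$. Arrange the elements $u_i$ of an anchor of $B_n$ in a $D\times D$ array, whose rows are paths of $1$-edges and whose columns are paths of $D$-edges. At most $g$ rows and at most $g$ columns are split between $X_p$ and $Y_p$. Some column is not split, so the unsplit rows all lie in $X_p$ or all lie in $Y_p$. We say accordingly that the \emph{side} of the anchor at $p$ is $X$ or $Y$.

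\emph{The side is constant on each $T_h$.} If $p$ and $p+1$ are thin, then $X_{p+1}\setminus X_p$ has at most $b$ elements. As $D>2g+b$, some row avoids these elements and is unsplit at both $p$ and $p+1$.

\emph{On each $T_h$, all anchors have the same side.} This is clear for $h=0$ and $h=q$. Otherwise $|T_h|=m-D>(N+1)|B_n|$, so for some $p\in T_h$ no element of the image has level in $[p-N,p]$. For this $p$ the image of $X_p$ lies in $\Left(p)$, so fewer than $N$ of the $N$-edges join $X_p$ to $Y_p$. Thus, for some residue modulo $N$, all vertices $u_i$ of $B_n$ with $i$ in that residue class lie on one side. Every row of every anchor contains such a vertex, since $D\ge N$.

It follows that for some $h$ all anchors have side $Y$ at $p=\max T_{h-1}$ and side $X$ at $p'=\min T_h$. Each of the $q$ anchors has a row that is unsplit at both $p$ and $p'$, and this row lies in $X_{p'}\setminus X_p$. But $p'-p=D^2+D+1$ and a block has at most $3k+1$ elements, so $|X_{p'}\setminus X_p|<q$. This is a contradiction.
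\end{proof}

\section{Case A) in the proof of Theorem~\ref{thm:core}}\label{sec:A}

In this section $\A$ is monadically NIP, so (DP) and (IT) hold.

\subsection{Modules}

Let $P\subseteq\A$. A set $Z\subseteq\U$ is a \emph{$P$-module} if for all tuples $\bar z,\bar z'$ from $Z$,
\[
\bar z\equiv_P\bar z'\quad\text{implies}\quad\bar z\equiv_{P\cup(\U\setminus Z)}\bar z'.
\]
It suffices to check this for $r$-tuples. Singletons are $P$-modules for every $P$.

\begin{lemma}\label{lem:mod}\leavevmode
\begin{enumerate}
\item[(a)] A $P$-module is a $P'$-module whenever $P\subseteq P'$.
\item[(b)] The $\A$-invariant $\A$-modules are closed under complement and finite intersection.
\item[(c)] Let $Z_1,\dots,Z_m$ be disjoint $P$-modules, and let $\bar z_i\equiv_P\bar z'_i$ be tuples from $Z_i$. Then $\bar z_1\cdots\bar z_m\equiv_P\bar z'_1\cdots\bar z'_m$.
\item[(d)] Let $\mathcal Z$ be a nonempty family of $P$-modules, all containing a set $R$. Suppose that every $r$-type over $P$ realized in a member of $\mathcal Z$ is realized in $R$. Then $\bigcup\mathcal Z$ is a $P$-module, and every $r$-type over $P$ realized in it is realized in $R$.
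\end{enumerate}
\end{lemma}

\begin{proof}
(a) If $\bar z\equiv_{P'}\bar z'$, apply the definition to $\bar z\bar p$ and $\bar z'\bar p$, for all tuples $\bar p$ from $P'\cap Z$.

(b) Let $\bar w\equiv_\A\bar w'$ lie outside $Z$, and let $\bar z$ lie in $Z$. Take $g\in\Aut(\U/\A)$ with $g\bar w'=\bar w$. Then $g\bar z$ lies in $Z$, so $\bar z\bar w\equiv_\A(g\bar z)\bar w\equiv_\A\bar z\bar w'$. This proves closure under complement.

Now let $\bar z\equiv_\A\bar z'$ lie in $Z_1\cap Z_2$. For every $\bar w$ from $Z_1\setminus Z_2$ we have $\bar z\bar w\equiv_\A\bar z'\bar w$, because $Z_2$ is a module. These two tuples have the same type over $\A\cup(\U\setminus Z_1)$, because $Z_1$ is a module. So $Z_1\cap Z_2$ is a module.

(c) Replace the tuples one at a time.

(d) Let $Y=\bigcup\mathcal Z$, and let $\bar y$ be an $r$-tuple from $Y$ with an entry outside $R$. Choose $Z\in\mathcal Z$ containing that entry. Replace the subtuple of all entries that lie in $Z$ by a tuple from $R$ of the same type over $P$. This preserves the type of $\bar y$ over $P\cup(\U\setminus Y)$ and leaves fewer entries outside $R$. Hence every $r$-tuple from $Y$ has the same type over $P\cup(\U\setminus Y)$ as some tuple from $R$. For tuples from $R$ this type is determined by the type over $P$, since $R$ lies in a $P$-module contained in $Y$.
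\end{proof}

\subsection{Passing to a quotient}

A \emph{stage} is a pair $(P,E)$, where $P\subseteq\A$ is finite and $E$ is a $P$-invariant equivalence relation on $\U$. The group $\Aut(\U/P)$ acts on the $E$-classes. For finite sets $X,X'$ of $E$-classes labeled in a quasi-order $Q$, write $X\le_PX'$ if some element of $\Aut(\U/P)$ maps each class in $X$ to a class in $X'$ with a greater or equal label. The stage is \emph{tame} if:
\begin{enumerate}
\item[(T1)] $\le_P$ is a \wqo\ whenever $Q$ is;
\item[(T2)] for some $\gamma\ge1$ and all $n\ge1$, there are at most $\gamma^n$ orbits of $n$-element sets of $E$-classes.
\end{enumerate}
Case A) says exactly that the stage $(\emptyset,=)$ is tame. A stage with finitely many classes is tame, since finite products of well quasi-orders are well quasi-orders.

We say that a stage $(P',E')$ \emph{follows} $(P,E)$ if:
\begin{itemize}
\item $P'\supseteq P$, and $P'$ realizes every $1$-type over $P$;
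\item $E'\supseteq E$, and every $E'$-class is a $P$-module;
\item every $E'$-class that meets $P'$ is a single $E$-class.
\end{itemize}
Note that the $E'$-classes must be modules over the \emph{smaller} set $P$.

\begin{lemma}\label{lem:descent}
If $(P',E')$ follows $(P,E)$ and is tame, then $(P,E)$ is tame.
\end{lemma}

\begin{proof}
Let $X$ be a finite set of $E$-classes. Let $D_1,\dots,D_m$ be the $E'$-classes that contain members of $X$, and let $X|D_i$ be the \emph{part} of $X$ inside $D_i$. We use two observations.

\emph{Splitting.} If $|X|\ge2$, we can move $X$ by an element of $\Aut(\U/P)$ so that $m\ge2$. Indeed, move one member of $X$ so that it meets $P'$. That member is then a whole $E'$-class.

\emph{Gluing.} Let $g\in\Aut(\U/P')$, and suppose that $h_i\in\Aut(\U/P)$ maps the members of $X|D_i$ into $gD_i$. Then a single element of $\Aut(\U/P)$ acts on every $X|D_i$ as $h_i$ does. Indeed, let $\bar z_i$ list representatives of the members of $X|D_i$. The tuples $g\bar z_i$ and $h_i\bar z_i$ lie in the $P$-module $gD_i$ and have the same type over $P$. By Lemma~\ref{lem:mod}(c),
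\[
\bar z_1\cdots\bar z_m\ \equiv_P\ (g\bar z_1)\cdots(g\bar z_m)\ \equiv_P\ (h_1\bar z_1)\cdots(h_m\bar z_m).
\]

Suppose that (T1) fails for a \wqo\ $Q$. Choose a bad sequence $X_0,X_1,\dots$ in which each $|X_n|$ is as small as possible given the earlier terms. Labeled sets of at most one class form a \wqo, so $|X_n|\ge2$ for almost all $n$. By splitting, we may assume that each of these $X_n$ has at least two parts.

Let $Q'$ be the set of all labeled proper subsets of the $X_n$, ordered by $\le_P$. It is a \wqo. Otherwise it contains a bad sequence $Y_0,Y_1,\dots$ with $Y_i\subsetneq X_{n_i}$, and after dropping an initial segment we have $n_0\le n_i$ for all $i$. Then $X_0,\dots,X_{n_0-1},Y_0,Y_1,\dots$ is bad, contrary to minimality.

For large $n$, regard $X_n$ as a set of $E'$-classes, each labeled by its part, which is an element of $Q'$. By (T1) for $(P',E')$, there are $n<n'$ and $g\in\Aut(\U/P')$ such that $X_n|D\le_PX_{n'}|gD$ for every part $X_n|D$ of $X_n$. Gluing gives $X_n\le_PX_{n'}$, a contradiction.

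For (T2), let $\gamma$ be the constant of $(P',E')$, and let $f(n)$ count the orbits of $n$-element sets of $E$-classes. In each orbit of finite sets of $E'$-classes fix a representative and enumerate it. A set $X$ of size $n\ge2$ can be moved so that $m\ge2$ and $D_1,\dots,D_m$ is such a representative. By gluing with $g$ the identity, the orbit of $X$ is determined by this representative and the orbits of the $m$ parts. Hence
\[
f(n)\ \le\ \sum_{m\ge2}\gamma^m\sum_{\substack{n_1+\dots+n_m=n\\ n_i\ge1}}f(n_1)\cdots f(n_m).
\]
Unfolding this gives a sum over plane rooted trees with $n$ leaves and no node with exactly one child. Such a tree has fewer than $2n$ nodes. So there are at most $16^n$ trees, and each contributes at most $\gamma^{2n}f(1)^n$.
\end{proof}

\subsection{Finding modules with finitely many types}

We recall some standard facts. Every type over $\A$ extends to a type $\mathfrak q$ over $\U$ that is finitely satisfiable in $\A$. Such a type does not distinguish between parameter tuples that have the same type over $\A$. A \emph{Morley sequence} of $\mathfrak q$ is a $\Q$-indexed sequence in which each term realizes $\mathfrak q$ over $\A$ and the earlier terms. The Morley sequences of $\mathfrak q$ are indiscernible over $\A$ and form a single orbit of $\Aut(\U/\A)$. Any two of them can be continued by a common third one, so that both concatenations are again Morley sequences. Consequently:
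\begin{enumerate}
\item[$(\ast)$] if all Morley sequences of $\mathfrak q$ are indiscernible over $B$, then they all have the same type over $B$.
\end{enumerate}

\begin{lemma}\label{lem:finite}
Every $b\in\U\setminus\A$ belongs to an $\A$-invariant $\A$-module that realizes only finitely many $r$-types over $\A$.
\end{lemma}

\begin{proof}
Fix an extension of $\tp(b/\A)$ that is finitely satisfiable in $\A$, and let $\mathcal I$ be the set of its Morley sequences. Let $Z$ be the set of elements that cut some member of $\mathcal I$, and let $W=\U\setminus Z$. Both sets are $\A$-invariant, and $\A\subseteq W$. The members of $\mathcal I$ are non-constant and one of them contains $b$, so $b\in Z$.

\emph{$Z$ is a module.} By (IT), every $I\in\mathcal I$ is indiscernible over $W$. By $(\ast)$, all members of $\mathcal I$ have the same type over $W$.

Let $\bar w$ be a tuple from $W$. Let $\mathfrak q\supseteq\tp(\bar w/\A)$ be finitely satisfiable in $\A$, and let $J$ be any Morley sequence of $\mathfrak q$. Then $J$ lies in $W$. Realizing $\mathfrak q$ over a member of $\mathcal I$ and conjugating over $\A$, we see that $J$ is indiscernible over some member of $\mathcal I$. Since all members have the same type over $W$, it is indiscernible over each of them. So $I$ and $J$ are mutually indiscernible for every $I\in\mathcal I$.

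By (DP), no element of $Z$ cuts $J$. By (IT), $J$ is indiscernible over $\A\cup Z$. Every realization of $\tp(\bar w/\A)$ occurs in some such $J$, so by $(\ast)$ all these realizations have the same type over $\A\cup Z$. Thus $W$ is an $\A$-module, and by Lemma~\ref{lem:mod}(b) so is $Z$.

\emph{$Z$ has finitely many $r$-types.} Suppose that $r$-tuples $\bar z_n=(z_{n,1},\dots,z_{n,r})$ from $Z$, for $n\in\N$, have distinct types over $\A$. The space of these types is compact and metrizable. So we may assume that they converge to a type different from all of them.

Each $\bar z_n$ differs from the limit on an atomic formula with parameters $\bar e_n$ from $\A$. The signature is finite, so after passing to a subsequence there is one atomic or negated atomic formula $\alpha$ such that
\begin{equation}\label{eq:alpha}
\alpha(\bar z_n,\bar e_n)\quad\text{and}\quad\neg\alpha(\bar z_n,\bar e_{n'})\ \text{ for all }n'<n.
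\end{equation}
Choose $I_{n,l}\in\mathcal I$ that is cut by $z_{n,l}$. The cut is witnessed by an atomic formula and two increasing tuples of at most $r$ indices each. By reindexing $I_{n,l}$ and passing to a subsequence, we may assume that this witness depends only on $l$.

Fix $I\in\mathcal I$. Since all $\bar e_n$ lie in $\A$, the sequence $I$ is indiscernible over them, and each $I_{n,l}$ has the same type over them as $I$.

By Ramsey's theorem and compactness there is a sequence $(\bar z_s,\bar e_s,I_{s,1},\dots,I_{s,r})_{s\in\Q}$, indiscernible over $I$, that satisfies every formula over $I$ true of all increasing tuples from the original sequence. In what follows, all indices refer to the new sequence. Put $J=(\bar e_s)_{s\in\Q}$. Then $I$ and $J$ are mutually indiscernible, each $I_{0,l}$ has the same type over $J$ as $I$, and $z_{0,l}$ cuts $I_{0,l}$.

By (DP), no $z_{0,l}$ cuts $J$. By (IT), $J$ is indiscernible over $\bar z_0$. But \eqref{eq:alpha} gives $\alpha(\bar z_0,\bar e_0)$ and $\neg\alpha(\bar z_0,\bar e_{-1})$, a contradiction.
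\end{proof}

\subsection{Reaching a finite quotient}

Choose finite sets $\emptyset=P_0\subseteq P_1\subseteq\cdots$ with union $\A$, such that $P_{j+1}$ realizes every $1$-type over $P_j$. Let $E_0$ be equality. Let $E_{j+1}$ be maximal under inclusion among the relations $E$ for which $(P_{j+1},E)$ follows $(P_j,E_j)$. There are finitely many candidates, and $E_j$ is one of them by Lemma~\ref{lem:mod}(a) and induction.

\begin{lemma}\label{lem:stop}
Some $E_j$ has finitely many classes.
\end{lemma}

\begin{proof}
Suppose not. The relations $E_j$ increase, so by compactness some $b\in\U$ is not $E_j$-equivalent to any element of $\A$, for any $j$.

By Lemma~\ref{lem:finite}, $b$ lies in an $\A$-invariant $\A$-module $Z$ with finitely many $r$-types over $\A$. Choose $Z$ with as few $1$-types as possible. By Lemma~\ref{lem:mod}(b):
\begin{enumerate}
\item[$(\dagger)$] every $\A$-invariant $\A$-module either contains $Z$ or is disjoint from it.
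\end{enumerate}
Choose $j$ so that the finitely many $r$-types of $Z$ have distinct restrictions to $P_j$. Write $P=P_j$, $P'=P_{j+1}$ and $E=E_{j+1}$. For tuples from $Z$ the relations $\equiv_P$ and $\equiv_\A$ coincide, so $Z$ is a $P$-module. We shall contradict the maximality of $E$.

\medskip\noindent
\emph{Step 1: $Z$ is disjoint from $\A$ and is a union of at least two $E$-classes.}
The $E$-class of an element of $\A$ is an $\A$-invariant $\A$-module that omits $b$. By $(\dagger)$ it is disjoint from $Z$.

Let $z\in Z$. Every formula in $\tp(z/\A)$ is satisfied by an element of $\A$, and no such element is $E$-equivalent to $z$. By compactness there is $z'\equiv_\A z$ in a different $E$-class, and $z'\in Z$ by invariance. An element outside $Z$ cannot distinguish $z$ from $z'$ over $\A$, so it cannot be $E$-equivalent to $z$.

\medskip\noindent
\emph{Step 2: a finite sample of $Z$.}
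Let $\tau$ be the set of $r$-types over $P$ realized in $Z$. We find a finite set $R\subseteq Z$ that realizes all of $\tau$ and has the following property.
\begin{enumerate}
\item[$(\ddagger)$] If $D$ is a $P$-module and $D\cap R$ is a union of $\equiv_P$-classes of $R$, then $R\subseteq D$ or $R\cap D=\emptyset$.
\end{enumerate}
Let $Z'$ be one of the finitely many nonempty proper subsets of $Z$ that are unions of $\equiv_P$-classes of $Z$. It is $\A$-invariant, so by $(\dagger)$ it is not an $\A$-module. Hence there are tuples $\bar z\equiv_P\bar z'$ from $Z'$ that have different types over $\U\setminus Z'$. Since $Z$ is a $P$-module, there is a tuple $\bar w$ from $Z\setminus Z'$ with $\bar z\bar w\not\equiv_P\bar z'\bar w$.

Let $R$ consist of realizations of all types in $\tau$, together with $\bar z,\bar z',\bar w$ for every $Z'$. Then no $P$-module $D$ satisfies $D\cap R=Z'\cap R$, which proves $(\ddagger)$.

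A \emph{copy} of $R$ is an image of $R$ under $\Aut(\U/P')$. Copies also realize $\tau$ and satisfy $(\ddagger)$.

\medskip\noindent
\emph{Step 3: maximal modules.}
Call a set \emph{admissible} if it is a $P$-module, is a union of $E$-classes, is disjoint from $P'$, and realizes only $r$-types from $\tau$. The set $Z$ and its images under $\Aut(\U/P')$ are admissible.

For a copy $R_1$ of $R$, let $Y(R_1)$ be the union of all admissible sets that contain $R_1$. By Lemma~\ref{lem:mod}(d) it is admissible, and it is clearly $(P'\cup R_1)$-invariant. If a copy $R_2$ lies in $Y(R_1)$, then $Y(R_1)\subseteq Y(R_2)$. In particular $R_1\subseteq Y(R_2)$, and so $Y(R_1)=Y(R_2)$.

\medskip\noindent
\emph{Step 4: any two of the sets $Y(R_1)$ are equal or disjoint.}
After applying an automorphism, it suffices to compare $Y_1=Y(R_1)$ with $Y=Y(R)$. Choose an image $R^*$ of $R$ under $\Aut(\U/\A)$ such that $\tp(R_1/\A\cup R^*)$ is finitely satisfiable in $\A$. To get it, realize a finitely satisfiable extension of $\tp(R_1/\A)$ over $\A\cup R$, and conjugate the realization back to $R_1$ over $\A$. We have $R^*\subseteq Z\subseteq Y$, so $Y=Y(R^*)$.

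Elements of $R^*$ with the same type over $P$ have the same type over $\A$. By finite satisfiability they have the same type over $\A\cup R_1$. Since $Y_1$ is $(P'\cup R_1)$-invariant, $Y_1\cap R^*$ is a union of $\equiv_P$-classes of $R^*$. By $(\ddagger)$, either $R^*\subseteq Y_1$, in which case $Y_1=Y$, or $R^*\cap Y_1=\emptyset$.

In the second case, $Y$ is invariant over $P'\cup R^*$, and this set lies outside the $P$-module $Y_1$. So whether an element of $Y_1$ belongs to $Y$ depends only on its type over $P$. By $(\ddagger)$ for $R_1$, either $R_1\subseteq Y$, in which case $Y_1=Y$, or $R_1\cap Y=\emptyset$. Every $1$-type over $P$ realized in $Y_1$ is realized in $R_1$, so the last alternative gives $Y_1\cap Y=\emptyset$.

\medskip\noindent
\emph{Step 5: the merge.}
Let $E^*$ be the equivalence relation whose classes are the sets $Y(R_1)$, for all copies $R_1$, together with the $E$-classes outside these sets. It is well defined by Step 4, and it is $P'$-invariant. Its classes are $P$-modules, and those that meet $P'$ are the same as for $E$. So $(P_{j+1},E^*)$ follows $(P_j,E_j)$. But $Y(R)\supseteq Z$ contains at least two $E$-classes by Step 1. Hence $E^*\supsetneq E_{j+1}$, contrary to maximality.
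\end{proof}

\paragraph{Summary.}
By Lemma~\ref{lem:stop}, some stage $(P_j,E_j)$ has finitely many classes and is therefore tame. Applying Lemma~\ref{lem:descent} $j$ times shows that $(\emptyset,=)$ is tame. This proves Case A), and with it Theorems~\ref{thm:core} and~\ref{thm:main}. \qed

\end{document}
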